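\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\dc}{d_{\rm c}}
\newcommand{\pc}{p_{\rm c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\hj}{\hat\jmath}

\title{The critical two-point function of marginal long-range models without a small parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study self-avoiding walk, percolation and the Ising model on $\Z^d$ with couplings comparable to $|x|^{-d-2}$. Chen and Sakai proved that the critical two-point function is asymptotic to a multiple of $|x|^{2-d}/\log|x|$ for $d\ge\dc$, provided that the coupling is sufficiently spread out. Here $\dc=6$ for percolation and $\dc=4$ otherwise.

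We prove the asymptotic formula without a spread-out parameter, and with relative error $(\log|x|)^{-1+o(1)}$. For the pure power law it holds for all three models in every dimension $d\ge\dc$. For a general coupling it holds for all three models if $d>\dc$, and for strictly self-avoiding walk also if $d=\dc$. For the other two models with a general coupling at $d=\dc$, it is equivalent to the bubble or triangle condition. The proof replaces the lace expansion by differential inequalities for a cut-off of the long bonds. It also applies to the decay $|x|^{-d-\alpha}$ with $\alpha<2$, above the upper-critical dimension.
\end{abstract}

\tableofcontents

\section{Introduction and the main results}
\subsection{Introduction}

A lattice model whose couplings decay as $|x|^{-d-\alpha}$ is expected to behave like random walk above the dimension $\dc=(\alpha\wedge2)m$. Here $m=2$ for self-avoiding walk (SAW) and the Ising model, and $m=3$ for percolation. At the crossover $\alpha=2$ the variance of a step diverges logarithmically. In this case Chen and Sakai \cite[Theorem~1.4]{cs19} proved that, for every $d\ge\dc$ and some $\epsilon>0$,
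\begin{equation}\label{CS}
G_{\pc}(x)=\frac1{\pc}\,\frac{\gamma_2/v_2}{|x|^{d-2}\log|x|}\Big(1+O\big((\log|x|)^{-\epsilon}\big)\Big),
\qquad \gamma_2=\frac{\Gamma(\frac{d-2}2)}{4\pi^{d/2}},
\end{equation}
where the step distribution $D$ satisfies $1-\hat D(k)=v_2|k|^2(\log\frac1{|k|}+O(1))$.

Their proof uses the lace expansion, which requires $D$ to be spread out over a large range $L$. The same is true of their earlier result for $\alpha\ne2$ \cite{cs15}, and of Liu's extension to near-critical estimates \cite{liu}. The recent random-walk method of Duminil-Copin, Markar, Panis and Slade \cite{dmps} also needs a small parameter. None of these results covers the simplest example, $D(x)\propto|x|^{-d-2}$.

Less is known without a small parameter. For reflection-positive Ising couplings, the infrared bound gives upper bounds and the bubble condition \cite{fils,af88,panis}. For percolation, Hutchcroft \cite{h1,h2,h3} developed a non-perturbative renormalization based on cutting off long bonds. It gives volume tails and scaling limits for $d>3\alpha$ and for $d=3\alpha<6$, and the estimate $G_{\pc}(x)\asymp|x|^{\alpha-d}$ when $\alpha<2$ and $d\ge3\alpha$. At $d=6$, $\alpha=2$, the high-dimensional theorems of \cite{h1} take the upper bound in \eqref{CS} as a hypothesis. To our knowledge, \eqref{CS} was not known for any of the three models without a small parameter.

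The main points of this paper are as follows.
\begin{itemize}
\item For $d>\dc$, the formula \eqref{CS} needs no spread-out parameter.
\item The same is true at $d=\dc$ for SAW with any coupling, and for classes of percolation and Ising couplings that include the pure power law.
\item Every $\epsilon<1$ is allowed in \eqref{CS}.
\end{itemize}

We borrow two things. The cut-off, and the backward integration in Lemma~\ref{back}, are Hutchcroft's \cite{h1}; he points out that they apply to other models. The differential inequalities of Proposition~\ref{DI} are classical, and we use them in the form given in \cite{dmps}.

There are three new ingredients. The first is a self-improving estimate which exploits the divergence of the variance (Section~\ref{s:cut}). The second is a two-sided comparison with random walk which is accurate pointwise (Section~\ref{s:2pt}). The third is an ergodic argument which rules out strong coupling for four-dimensional SAW (Section~\ref{s:dc}).

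\subsection{The models and the main results}
\subsubsection{The models}

A \emph{coupling} is a summable $\Z^d$-symmetric function $J\ge0$ with $J(o)=0$. Its two-point function $G^J$ is defined as follows.
\begin{itemize}
\item \emph{SAW.} $G^J(x)$ is the sum of $w_J(\gamma)=\prod_{i=1}^{|\gamma|}J(\gamma_i-\gamma_{i-1})$ over self-avoiding paths $\gamma$ from $o$ to $x$. Here $|\gamma|$ is the number of steps.
\item \emph{Percolation.} We assume $J\le1$ and occupy each bond $\{u,v\}$ independently with probability $J(v-u)$. Then $G^J(x)$ is the probability that $o$ is connected to $x$.
\item \emph{The Ising model.} $G^J(x)$ is the infinite-volume limit of $\langle\sigma_o\sigma_x\rangle$ for the weight $\exp(\sum_{\{u,v\}}J(v-u)\sigma_u\sigma_v)$, with free boundary conditions.
\end{itemize}
In each case $G^J$ is nondecreasing in $J$ and continuous under increasing limits. Let $\chi(J)=\|G^J\|_1$. We call $J$ \emph{critical} if $\chi(J)=\infty$ and $\chi(qJ)<\infty$ for all $q<1$. In the notation of \cite{cs19}, the critical coupling is given by $J=\pc D$ for SAW and percolation, and by $\tanh J=\pc D$ for the Ising model.

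From now on $J$ is critical, $G=G^J$, and for some $\alpha\in(0,2]$
\begin{equation}\label{J}
J(x)\asymp|x|^{-d-\alpha}\qquad[x\ne o].
\end{equation}
Let $A$ and $A'$ be the lower and upper limits of $|x|^{d+\alpha}J(x)$ as $|x|\to\infty$, and put
\[
\psi(k)=\sum_y(1-\cos k\cdot y)J(y),\qquad Z(R)=\frac1{2d}\sum_{|y|\le R}|y|^2J(y).
\]
For $\alpha=2$ we have $Z(R)\asymp\log R$ and $\psi(k)=|k|^2(Z(1/|k|)+O(1))$. Under the hypothesis on $\hat D$ stated after \eqref{CS}, this gives $Z(R)=\pc v_2\log R+O(1)$.

We write $f\lesssim g$ for $f=O(g)$, with a constant that may depend on $J$, and $\#$ for cardinality.

\subsubsection{The main results}

\begin{theorem}\label{main}
Let $\alpha=2$ and $d\ge\dc$. If $d=\dc$ and the model is percolation or the Ising model, assume one of the following.
\begin{itemize}
\item[(a)] $G^{*m}(o)<\infty$.
\item[(b)] $A\ge A_0$, where $A_0$ depends only on the model and on an upper bound for $A'/A$.
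\item[(c)] The model is the Ising model and $J$ is reflection positive.
\item[(d)] The model is percolation and $J(x)=1-e^{-W(\|x\|)}$ for a norm $\|\cdot\|$ and a decreasing differentiable $W$. Moreover $|W'(r)|=c(1+\delta_r)r^{-9}$, with $c>0$, $\delta_r\to0$ and $\int^\infty|\delta_r|\dd r/r<\infty$.
\end{itemize}
Then $G$ is finite, and there is a $C<\infty$ such that, as $|x|\to\infty$,
\begin{equation}\label{asy}
G(x)=\frac{\gamma_2}{Z(|x|)\,|x|^{d-2}}\bigg(1+O\Big(\frac{(\log\log|x|)^C}{\log|x|}\Big)\bigg).
\end{equation}
\end{theorem}

The spread-out couplings of \cite{cs19} have $A\gtrsim L^2$ with $A'/A$ bounded, so they satisfy (b) for large $L$. The pure power law satisfies (d). It also satisfies (c), since $|x|^{-6}$ is a positive mixture of Yukawa potentials on $\R^4$. Conversely, \eqref{asy} implies (a), by the convolution bounds \cite[Lemma~3.5]{cs19}. With the standard consequences of (a) \cite{a82,af86,an84,ba91,ms93}, we obtain the following.

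\begin{corollary}
For $J(x)\propto|x|^{-d-2}$, the formula \eqref{asy} holds for all three models in every dimension $d\ge\dc$. In every case of Theorem~\ref{main} the bubble or triangle condition holds. Hence the susceptibility, the percolation probability and the magnetization have their mean-field exponents.
\end{corollary}

For $\alpha<2$ we compare $G$ with the Green function
\[
S(x)=\int_{[-\pi,\pi]^d}\frac{e^{-ik\cdot x}}{\psi(k)}\frac{\dd k}{(2\pi)^d},
\]
whose asymptotic behavior is given in \cite[Proposition~2.1]{cs15}.

\begin{theorem}\label{main2}
Let $\alpha<2$ and $d>\dc$. For all three models there is a $\kappa>0$ such that $G(x)=S(x)+O(|x|^{\alpha-d-\kappa})$.
\end{theorem}

\begin{remark}
One case is not settled. This is percolation or the Ising model at $d=\dc$, with a coupling that satisfies none of (b)--(d). There we prove only that \eqref{asy} is equivalent to (a). We do not claim that the $\log\log$ factor in \eqref{asy} is necessary. Our constants depend on $J$, whereas those of \cite{cs19} are uniform in large $L$.
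\end{remark}

\section{Analysis for the cut-off models}\label{s:cut}

In this section the constants $c,C$ depend only on the model, $d$, $\alpha$ and an upper bound for $A'/A$.

\subsection{The cut-off and a list of known facts}

For $0<s\le\|J\|_1$, define $\lambda(s)\le\|J\|_\infty$ by $\sum_xJ(x)\wedge\lambda(s)=s$. Put
\[
J_s=(J-\lambda(s))_+,\qquad\Lambda_s=\{x:J(x)>\lambda(s)\},\qquad r_s=(A/s)^{1/\alpha}.
\]
Thus $s$ is the total mass removed from $J$. If $j_s$ is the uniform distribution on $\Lambda_s$, then $J_\mu-J_\nu=\int_\mu^\nu j_s\dd s$. By \eqref{J}, there are $c_0>0$ and $s_0=s_0(J)\le1$ such that, for $s\le s_0$,
\begin{equation}\label{geo}
\{0<|x|\le c_0r_s\}\subset\Lambda_s\subset\{|x|\le r_s/c_0\},\qquad\lambda(s)\asymp sr_s^{-d}.
\end{equation}
It follows that
\begin{equation}\label{jhat}
\hj_s(k)\ge0,\qquad1-\hj_s(k)\ge c\,r_s^2|k|^2\qquad[\,|k|\le c_0/r_s].
\end{equation}
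Fix a Schwartz function $h\ge0$ on $\R^d$ which is at least 1 on the unit ball, and whose Fourier transform is supported in that ball. Then $j_s(x)\le Cr_s^{-d}h(c_0x/r_s)$. By Poisson summation, every even $f\ge0$ in $\ell^1$ therefore satisfies
\begin{equation}\label{band}
\|f*j_s*f\|_\infty\le C\int_{|k|\le c_0/r_s}|\hat f(k)|^2\dd k.
\end{equation}

For $q\in[\frac34,1]$ we write $G_s=G^{qJ_s}$ and $\chi_s=\|G_s\|_1$, suppressing $q$. Since $J_s\le q'J$ for some $q'<1$, we have $\chi_s<\infty$.

\begin{proposition}[\cite{a82,an84,ms93}; see \cite{dmps}]\label{DI}
The map $s\mapsto G_s$ is locally Lipschitz in $\ell^1$. For almost every $s$,
\begin{equation}\label{flow}
-\partial_sG_s=q\,(G_s*j_s*G_s-E_s),\qquad0\le E_s\le G_s*H_s*G_s,
\end{equation}
where
\[
H_s(x)=\begin{cases}(G_s*j_s*G_s)(o)\,\delta_{o,x}&[\text{SAW and Ising}],\\ G_s(x)\,(G_s*j_s*G_s)(x)&[\text{percolation}].\end{cases}
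\]
\end{proposition}

We recall the reasons, which apply to any nonnegative direction of differentiation. For SAW, cut the walk at the differentiated step, and bound the indicator that the two parts meet by the number of common vertices. For the Ising model, use the Lebowitz and tree-diagram bounds $0\le-U_4(x_1,\dots,x_4)\le2\sum_z\prod_i\langle\sigma_{x_i}\sigma_z\rangle$. For percolation, use Russo's formula, the BK inequality and the tree-graph inequality. One works in finite volume and passes to the limit in the integrated inequalities.

Define
\[
e_s=\|E_s\|_1/\chi_s^2,\qquad b_s=\|G_s*j_s*G_s\|_\infty,\qquad\eps_s=\chi_s^{m-2}b_s.
\]
Summing \eqref{flow} over $x$ gives
\begin{equation}\label{mass}
\frac1{\chi_s}=\frac1{\chi(qJ)}+q\int_0^s(1-e_u)\dd u,\qquad 0\le e_s\le\|H_s\|_1\le\eps_s\le\frac{\chi_s^m}{\#\Lambda_s}.
\end{equation}
In particular, $s\chi_s\ge1$ when $q=1$.

\subsection{Comparison with random walk}

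\begin{lemma}\label{sand}
Let $q=1$, $0<\mu<\nu$ and $\chi_\nu(\nu-\mu)<1$. Put
\[
K=J_\mu-J_\nu,\qquad P=G_\nu*K,\qquad U=\sum_{n\ge0}P^{*n}*G_\nu,\qquad\bar H=\int_\mu^\nu H_s\dd s.
\]
Then $0\le U-G_\mu\le U*\bar H*U$. For percolation, $\bar H\le U^2$ pointwise.
\end{lemma}

\begin{proof}
Define $U_s$ in the same way, with $s$ in place of $\mu$. Then $-\partial_sU_s=U_s*j_s*U_s$ and $U_\nu=G_\nu$. The difference $\Delta_s=U_s-G_s$ solves $-\partial_s\Delta_s=(U_s+G_s)*j_s*\Delta_s+E_s$. In the commutative algebra $(\ell^1,*)$ this gives
\[
\Delta_\mu=\int_\mu^\nu\exp_*\Big(\int_\mu^s(U_u+G_u)*j_u\dd u\Big)*E_s\dd s\ge0.
\]
The same argument gives $G_s\le U_s$ for every $s\in[\mu,\nu]$. Insert this and $E_s\le U_s*H_s*U_s$ in the display. The upper bound follows, because $\exp_*(\int_\mu^sU_u*j_u\dd u)*U_s=U$. For percolation, integrate $H_s\le U\cdot(-\partial_sU_s)$.
\end{proof}

For a fixed $k$ we write $\phi_s=\hat G_s(k)/\chi_s\in[-1,1]$. When $\phi_s>0$ we also write $f_s=1/\hat G_s(k)-1/\chi_s\ge0$, so that $\chi_sf_s=1/\phi_s-1$.

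\begin{lemma}\label{flem}
Wherever $\phi_s>0$, we have $|-\partial_sf_s-q(1-\hj_s(k))|\le3\eps_s\chi_sf_s/\phi_s$.
\end{lemma}

\begin{proof}
We drop the subscript $s$. By \eqref{flow},
\[
-\frac{\partial f}q=1-\hj(k)-\frac{\hat E(0)-\hat E(k)}{\hat G(k)^2}+\hat E(0)\Big(\frac1{\hat G(k)^2}-\frac1{\chi^2}\Big).
\]
The last term lies between $0$ and $\eps(\phi^{-2}-1)\le2\eps\chi f/\phi$. Multiplying $0\le E\le G*H*G$ by $1-\cos k\cdot x$ and summing gives
\[
0\le\frac{\hat E(0)-\hat E(k)}{\hat G(k)^2}\le\eps(\phi^{-2}-1)+\hat H(0)-\hat H(k).
\]
The difference $\hat H(0)-\hat H(k)$ vanishes for SAW and the Ising model. For percolation it is at most $b(\chi-\hat G(k))\le\eps\chi f$.
\end{proof}

\subsection{Decay of the interaction}

The aim of this section is the following proposition.

\begin{proposition}\label{decay}
Let $q=1$ and $t=\log(1/s)$.
\begin{itemize}
\item[(i)] If $d>\dc$, then $s\chi_s\le2$ and $\eps_s\lesssim s^{d/\alpha-m}$ for small $s$.
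\item[(ii)] Let $\alpha=2$. Suppose that $d>\dc$, or that $d=\dc$ and either $A\ge A_0$ or
\begin{equation}\label{crit}
\liminf_{s\downarrow0}s\chi_s=1.
\end{equation}
Then, for small $s$ and $|k|\le c_0/r_s$,
\begin{equation}\label{decay2}
s\chi_s\le2,\qquad\eps_s\lesssim\frac{\log t}{t^2},\qquad b_s\lesssim s^{d/2-2}\,\frac{\log t}{t^2},\qquad|\hat G_s(k)|\lesssim\frac1{t|k|^2}.
\end{equation}
\end{itemize}
\end{proposition}

We need two lemmas. The first controls the susceptibility in terms of larger length scales.

\begin{lemma}\label{back}
Let $\eta\le\frac14$ and $q\in[\frac34,1)$. Suppose that $e_s\le\eta$ for those $s\le s_1$ at which $s\chi_s\le2$. Then
\[
s\chi_s\le\frac1{q(1-\eta)}\le\frac{16}9\qquad[s\le s_1].
\]
If the hypothesis holds for every $q\in[\frac34,1)$, then the conclusion also holds for $q=1$.
\end{lemma}

\begin{proof}
The function $y=1/\chi_s$ has $y(0+)>0$. It satisfies $y'\ge q(1-\eta)>\frac12$ wherever $y\ge s/2$. Hence $y\ge q(1-\eta)s$. For the last assertion, let $q\uparrow1$.
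\end{proof}

The second lemma controls the interaction in terms of smaller length scales. It uses the fact that, for $\alpha=2$, every scale contributes equally to the variance. Let $\bar b_s$ be the right-hand side of \eqref{band} with $f=G_s$. Then $b_s\le\bar b_s$, and $\bar b_s$ is continuous in $s$.

\begin{lemma}\label{key}
Let $\alpha=2$, $d\ge4$, $\theta\le\frac1{16}$ and $\nu=\mu e^{1/\theta}\le s_0$. Suppose that $s\chi_s\le2$ and $\eps_s\le\theta$ for $s\in(\mu,\nu]$. Then
\[
|\hat G_\mu(k)|\le\frac{C\theta}{A|k|^2}\quad[\,|k|\le c_0/r_\mu],\qquad\bar b_\mu\le C\mu^{-2}r_\mu^{-d}\,\theta^2\log\frac1\theta.
\]
\end{lemma}

\begin{proof}
Fix $|k|\le c_0/r_\mu$, and note that $1/\mu\le C/(A|k|^2)$. We use $\tau=\log\chi_s$ as time; it increases as $s$ decreases. By \eqref{flow},
\begin{equation}\label{phi}
\frac{\mathrm d\phi}{\mathrm d\tau}=\frac{\hj\,\phi^2-\hat E(k)/\chi^2}{1-e}-\phi,\qquad\frac{|\hat E(k)|}{\chi^2}\le e\le\theta.
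\end{equation}
Since $\hj\ge0$, the right-hand side is at least $-2\theta-\phi$. Hence $\hat G_\mu(k)\ge-\chi_\nu-2\theta\chi_\mu\ge-C\theta/\mu$.

For the upper bound, let $\sigma$ be the largest $s\in[\mu,\nu]$ with $\phi_s\le\frac14$. Put $\sigma=\mu$ if there is none. We first show that
\begin{equation}\label{sig1}
\chi_\sigma\le C\theta/(A|k|^2).
\end{equation}
If $\sigma\ge\nu e^{-1/(2\theta)}$, this follows from $\chi_\sigma\le2/\sigma\le C\theta/\mu$. Otherwise $\phi_s\ge\frac14$ on $[\sigma,\nu]$, an interval of length at least $1/(2\theta)$ in the variable $t=\log(1/s)$. On this interval, Lemma~\ref{flem} and \eqref{jhat} give
\[
\frac{\mathrm df}{\mathrm dt}\ge cA|k|^2-24\theta f.
\]
Therefore $f_\sigma\ge cA|k|^2/\theta$. Since $f_\sigma\le3/\chi_\sigma$, we obtain \eqref{sig1}.

Next we show that
\begin{equation}\label{sig2}
\hat G_\mu(k)\le C\chi_\sigma+C\theta\chi_\mu.
\end{equation}
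This is trivial if $\sigma=\mu$, so suppose $\phi_\sigma\le\frac14$. For $0\le\phi\le\frac14$, the right-hand side of \eqref{phi} is at most $2\theta-\frac23\phi$. Thus $\phi$ stays below $\frac14$ after the time $\tau_\sigma$, and its positive part obeys $\phi_+\le e^{-2(\tau-\tau_\sigma)/3}+3\theta$. Insert this into $\frac{\mathrm d}{\mathrm d\tau}(e^\tau\phi_+)\le2e^\tau(\phi_+^2+\theta)$ and integrate. The result is $\phi_+\le Ce^{-(\tau-\tau_\sigma)}+C\theta$, which is \eqref{sig2}.

This proves the first assertion. Together with $\chi_\mu\le2/\mu$, it gives $|\hat G_\mu(k)|\le C\mu^{-1}(1\wedge\theta(r_\mu|k|)^{-2})$. The second assertion follows by integration, as $d\ge4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{decay}]
By \eqref{geo} and \eqref{mass}, for every $q$,
\begin{equation}\label{crude}
s\chi_s\le2\quad\Longrightarrow\quad\eps_s\le CA^{-d/\alpha}s^{d/\alpha-m}.
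\end{equation}
Part (i) now follows from Lemma~\ref{back}.

For (ii), note that Lemma~\ref{key} gives $\eps_\mu\le\chi_\mu^{m-2}\bar b_\mu\le C_1A^{-d/2}\theta^2\log(1/\theta)$. Call $\theta\le\frac1{16}$ \emph{admissible} if this bound is at most $\theta/2$. It suffices to find an admissible $\theta$ and an $s_1\le s_0$ such that, for $q=1$,
\begin{equation}\label{start}
s\chi_s\le2,\qquad\eps_s\le\theta\qquad[s\le s_1].
\end{equation}
Indeed, induction then gives $\eps_s\le2^{-n}\theta$ for $s\le s_1\exp(-2^n/\theta)$, so that $\eps_s\lesssim1/t$. One more application of Lemma~\ref{key}, with $\theta$ a large multiple of $1/t$, gives \eqref{decay2}.

If $d>\dc$, then \eqref{start} follows from (i). If $d=\dc$ and $A$ is large, it follows from \eqref{crude} and Lemma~\ref{back}, with $\theta=CA^{-m}$.

It remains to treat $d=\dc$ under \eqref{crit}. Take $M$ so large that $\theta=2/\log M$ is admissible. Choose $\nu\le s_0$ with $\nu\chi(\frac34J)\le1$ and such that, for $q=1$,
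\[
\int_0^\nu e_u\dd u=\nu-\frac1{\chi_\nu}\le\frac\nu{2M}.
\]
Put $s_1=\nu/\sqrt M$ and let $s\in[\nu/M,s_1]$. Then $s\chi_s\le2$ and $1/\chi_\nu-(\nu-s)\ge s/2$. Apply Lemma~\ref{sand} with $\mu=s$. By \eqref{jhat},
\[
|\hat U(k)|\le\big(s/2+cA|k|^2\log M\big)^{-1}\qquad[\,|k|\le c_0/r_s].
\]
Now \eqref{band} gives $\eps_s\lesssim(\log M)^{-2}\log\log M$, which is at most $\theta$ for large $M$. By monotonicity, the bounds $s\chi_s\le2$ and $\eps_s\le\theta$ hold on $[\nu/M,s_1]$ for every $q\le1$. The logarithmic length of this interval is $1/\theta$.

Let $F(q)=\sup_{s\le s_1}s\chi_s$, and suppose that $F(q)\le2$. If $\eps_s\le\theta$ on $(\mu,s_1]$ for some $\mu\le\nu/M$, then Lemma~\ref{key} gives $\chi_\mu^{m-2}\bar b_\mu\le\theta/2$. By continuity, the bound $\eps_s\le\theta$ extends below $\mu$. Hence it holds for all $s\le s_1$. If $q<1$, Lemma~\ref{back} then yields $F(q)\le\frac{16}9$.

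The function $F$ is continuous on $[\frac34,1)$, because $|\partial_q\chi_s^{-1}|\le\|J\|_1$ and $\chi_s\le\chi(qJ)<\infty$. Also $F(\frac34)\le1$. Therefore $F\le\frac{16}9$ on $[\frac34,1)$, and also at $q=1$ by monotone convergence. The preceding paragraph, applied with $q=1$, gives \eqref{start}.
\end{proof}

\section{Analysis for the two-point function}\label{s:2pt}

In this section $q=1$, and constants may depend on $J$. We assume either that $\alpha<2$ and $d>\dc$, or that $\alpha=2$ and \eqref{decay2} holds. In both cases $\chi_s\asymp1/s$ and $\int_0^{\|J\|_1}\eps_s\chi_s\dd s<\infty$. Put
\[
\psi_s(k)=\sum_x(1-\cos k\cdot x)J_s(x),\qquad
\xi_s=\begin{cases}s^{-1/\alpha}&[\alpha<2],\\ \big(s^{-1}\log(e+1/s)\big)^{1/2}&[\alpha=2].\end{cases}
\]
Then $J_s$ is supported in $\{|x|\lesssim\xi_s\}$, and $\sum_x|x|^2J_s(x)\lesssim s\xi_s^2$.

\subsection{Bounds on the cut-off two-point function}

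\begin{lemma}\label{cutbd}
There are $c,c_1>0$ such that, for small $\nu$,
\begin{align}
G_\nu(x)&\lesssim\nu^{d/\alpha-1}e^{-c|x|/\xi_\nu}&&[\,|x|\ge\xi_\nu],\label{tail}\\
1/\hat G_\nu(k)&=1/\chi_\nu+\psi_\nu(k)+O(\eta_\nu\,\nu\xi_\nu^2|k|^2)&&[\,|k|\le c_1/\xi_\nu].\label{symb}
\end{align}
Here $\eta_\nu$ is a positive power of $\nu$ if $\alpha<2$, and $\eta_\nu=(\log\log\frac1\nu)^2/\log\frac1\nu$ if $\alpha=2$.
\end{lemma}

\begin{proof}
For $u\in\R^d$, let $M_s=\sum_xG_s(x)e^{u\cdot x}$ and $h_s=1/\chi_s-1/M_s\ge0$. Since $E_s$ is even, $\sum_xE_s(x)e^{u\cdot x}\ge\|E_s\|_1$. As long as $M_s$ is finite, \eqref{flow} therefore gives
\[
-\partial_sh_s\le\sum_x(\cosh u\cdot x-1)j_s(x)+2\eps_s\chi_sh_s.
\]
We have $h_s=0$ at $s=\|J\|_1$. By Gronwall's inequality, $h_s\lesssim|u|^2s\xi_s^2$ for $|u|\le1/\xi_s$. Hence, for a small $c_1$,
\begin{equation}\label{expm}
M_s\le2\chi_s\qquad[\,|u|\le c_1/\xi_s].
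\end{equation}
The finiteness of $M_s$ propagates as $s$ decreases. It is an open condition by Lemma~\ref{sand}, and the bound \eqref{expm} is closed by monotone convergence.

It follows from \eqref{expm} that $(G_s*j_s*G_s)(x)\lesssim s^{d/\alpha-2}e^{-c_1|x|/\xi_s}$. For $s\ge\nu$ and $|x|\ge\xi_\nu$ we have $2|x|/\xi_s\ge|x|/\xi_\nu+(s/\nu)^{1/2}$. Integrating over $s\ge\nu$ gives \eqref{tail}.

The bound \eqref{expm} also implies $1-\phi_s\lesssim\xi_s^2|k|^2$. Decrease $c_1$ if necessary. Then $\phi_s\ge\frac12$ and $\chi_sf_s\lesssim\xi_s^2|k|^2$ for all $s\ge\nu$ and $|k|\le c_1/\xi_\nu$. By Lemma~\ref{flem},
\[
|f_\nu-\psi_\nu(k)|\lesssim|k|^2\int_\nu^{\|J\|_1}\eps_s\xi_s^2\dd s.
\]
Proposition~\ref{decay} now gives \eqref{symb}.
\end{proof}

We take $c_1$ small enough that $c_1/\xi_\nu\le c_0/r_\nu$ for small $\nu$. Integrating \eqref{jhat} then gives $\psi_\nu(k)\gtrsim\nu\xi_\nu^2|k|^2$ for $|k|\le c_1/\xi_\nu$.

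\subsection{Reduction to low frequencies}

Let $R=|x|$ be large. We choose the parameters as follows, where $\vartheta>0$ is a small constant:
\[
\begin{array}{lllll}
\alpha=2:&\ell=\log R,&\xi_\nu=R/N^2,&\mu=R^{-2},&g=R^{2-d}/\ell,\\[3pt]
\alpha<2:&\ell=R,&\xi_\nu=R^{1-\vartheta},&\mu=R^{-\alpha(1+\vartheta)},&g=R^{\alpha-d}.
\end{array}
\]
In both cases $N=\lceil(\log\ell)^2\rceil$, so that $e^{-cN}$ is smaller than every power of $1/\ell$. For $\alpha=2$ we have $\nu\asymp N^4\ell R^{-2}$. A term is \emph{negligible} if it is $O(gN^C/\ell)$ when $\alpha=2$, or $O(gR^{-\kappa})$ for some $\kappa>0$ when $\alpha<2$.

Set
\[
\rho=\eta_\nu+\frac\nu\mu\sup_{s\le\nu}\eps_s.
\]
By Proposition~\ref{decay}, $\rho\lesssim N^C/\ell$ if $\alpha=2$. If $\alpha<2$, then $\rho\le R^{-\kappa_0}$, with $\kappa_0>0$ independent of small $\vartheta$. By \eqref{mass}, $1/\chi_\nu=\nu+O(\rho\mu)$. Hence Lemma~\ref{sand} applies, with $\|P\|_1<1$ and $\|U\|_1\le2/\mu$.

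We have $1/\hat U=1/\hat G_\nu-\hat K$ and $\hat K=\nu-\mu+\psi_\nu-\psi_\mu$. Therefore \eqref{symb} gives, on $B=\{|k|\le c_1/\xi_\nu\}$,
\begin{equation}\label{UP}
\hat U=\frac{1+O(\rho)}{\mu+\psi_\mu},\qquad\hat P=\frac{\hat K}{\nu+\psi_\nu}+O(\rho).
\end{equation}
Since $\psi_\mu\ge\psi_\nu\gtrsim\nu\xi_\nu^2|k|^2$ on $B$,
\begin{equation}\label{Q}
\int_B\frac{\dd k}{\mu+\psi_\mu(k)}\lesssim Q:=\begin{cases}gN^{2d}&[\alpha=2],\\ gR^{(d+\alpha)\vartheta}&[\alpha<2].\end{cases}
\end{equation}

\begin{proposition}\label{red}
Up to a negligible term, $G(x)$ is equal to
\[
I(x)=\int_B\hat U(k)\hat P(k)^Ne^{-ik\cdot x}\frac{\dd k}{(2\pi)^d}.
\]
\end{proposition}

\begin{proof}
The first two steps show that $U(y)-I(y)$ is negligible, uniformly in $|y|\ge R/3$.

\smallskip\noindent\emph{Few steps.}
For $n<N$, the function $P^{*n}*G_\nu$ is a convolution of fewer than $2N$ factors, each equal to $K$ or $G_\nu$. One of them must have an argument of size at least $R/(6N)$. Using $K\le J$, $\|P\|_1<1$ and \eqref{tail}, we obtain
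\[
\sum_{n<N}(P^{*n}*G_\nu)(y)\lesssim N^2\Big(\nu^{-2}(R/N)^{-d-\alpha}+\nu^{d/\alpha-1}e^{-cR/(N\xi_\nu)}\Big).
\]
This is negligible.

\smallskip\noindent\emph{High frequencies.}
The terms with $n\ge N$ sum to a function whose Fourier transform is $\hat U\hat P^N$. We claim that $|\hat P|\le1-c$ outside $B$. Note that $|\hat P|\le|\phi_\nu|\,|\hat K|/\|K\|_1$.

The function $K/\|K\|_1$ dominates a fixed multiple of the uniform distribution on $\{0<|x|\le c_0r_\nu\}$. Hence, for any fixed $c'>0$, the ratio $|\hat K|/\|K\|_1$ is bounded away from 1 on $\{|k|\ge c'/r_\nu\}$. This proves the claim for $\alpha<2$.

For $\alpha=2$, \eqref{decay2} gives $|\phi_\nu(k)|\lesssim(\xi_\nu|k|)^{-2}$ for $|k|\le c_0/r_\nu$. So there is a fixed integer $n$ such that $|\phi_\nu(nk)|\le\frac12$ whenever $c_1/\xi_\nu<|k|\le c_0/(nr_\nu)$. Since $\phi_\nu^2$ is a characteristic function, $1-\phi_\nu(nk)^2\le n^2(1-\phi_\nu(k)^2)$. This proves the claim for $\alpha=2$.

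By the claim and Parseval's identity,
\[
\int_{[-\pi,\pi]^d\setminus B}|\hat U||\hat P|^N\dd k\lesssim e^{-cN}\chi_\nu^3\|K\|_2^2\lesssim e^{-cN}\nu^{d/\alpha-1},
\]
where we used $\|K\|_2^2\le\nu\lambda(\nu)$. This is negligible. Combining the two steps with \eqref{Q} also gives $U(y)\lesssim Q$ for $|y|\ge R/3$.

\smallskip\noindent\emph{From $U$ to $G_\mu$.}
We have $\|\bar H\|_1\le\rho\mu$. One of the three factors in $(U*\bar H*U)(x)$ has an argument of size at least $R/3$. By Lemma~\ref{sand},
\[
0\le U(x)-G_\mu(x)\lesssim\rho Q+\mu^{-2}\sup_{|y|\ge R/3}\bar H(y).
\]
The first term is negligible. The second vanishes for SAW and the Ising model. For percolation it is $O(\mu^{-2}Q^2)$. This is $O(gR^{6-d}N^C/\ell)$ if $\alpha=2$, and $O(gR^{3\alpha-d+C\vartheta})$ if $\alpha<2$. Both are negligible.

\smallskip\noindent\emph{From $G_\mu$ to $G$.}
By \eqref{flow}, $0\le G-G_\mu\le\int_0^\mu b_s\dd s$. If $\alpha=2$, this is $O(g\log\ell/\ell)$ by \eqref{decay2}. If $\alpha<2$, then $b_s\lesssim s^{d/\alpha-2}$, and it is $O(gR^{-\vartheta(d-\alpha)})$. In particular, $G$ is finite everywhere.
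\end{proof}

\subsection{Proof of the asymptotic behavior}

\begin{proof}[Proof of Theorem~\ref{main2}]
By \eqref{UP} and \eqref{Q}, up to the negligible error $O(N\rho Q)$,
\[
I(x)=\int_B\frac1{\mu+\psi_\mu}\Big(\frac{\hat K}{\nu+\psi_\nu}\Big)^Ne^{-ik\cdot x}\frac{\dd k}{(2\pi)^d}.
\]
The random-walk Green function with Fourier transform $1/(s+\psi_s)$ satisfies \eqref{flow} with $E_s=0$, and it increases to $S$ as $s\downarrow0$. Everything in this section applies to it, with $H_s$ and $\eps_s$ replaced by 0. Hence $S(x)$ differs from the same integral by a negligible term.
\end{proof}

\begin{proof}[Proof that \eqref{decay2} implies \eqref{asy}]
Write $Z=Z(R)\asymp\ell$. On $B$, Taylor expansion and $\Z^d$-symmetry give $\psi_\nu(k)=|k|^2(Z(r_\nu)+O(1))$. Moreover,
\[
0\le\psi_\mu(k)-\psi_\nu(k)\lesssim|k|^2\log(\nu/\mu),\qquad Z-Z(r_\nu)=O(\log(R/r_\nu)),
\]
and both logarithms are $O(\log\ell)$. Thus \eqref{UP} becomes
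\[
\hat U=\frac{1+O(N^C/\ell)}{\mu+Z|k|^2},\qquad\hat P=\frac\nu{\nu+Z|k|^2}+O(N^C/\ell).
\]
By \eqref{Q}, these errors make a negligible contribution to $I(x)$. Dropping $\mu$ is also negligible, because $d\ge4$ and
\[
\int_B\frac{\mu\dd k}{Z|k|^2(\mu+Z|k|^2)}\lesssim\mu Z^{-2}\xi_\nu^{4-d}\log\ell.
\]
Since $Z/\nu\asymp\xi_\nu^2$, extending the integral from $B$ to $\R^d$ costs $O(Qe^{-cN})$. We are left with
\[
\int_{\R^d}\frac{e^{-ik\cdot x}}{Z|k|^2}\Big(1+\frac{Z|k|^2}\nu\Big)^{-N}\frac{\dd k}{(2\pi)^d}
=\E\int_T^\infty\frac{e^{-R^2/(4Zt)}}{(4\pi Zt)^{d/2}}\dd t,
\]
where $T$ is a sum of $N$ independent exponential variables of rate $\nu$.

The integral over all $t>0$ equals $\gamma_2R^{2-d}/Z$. With probability $1-O(e^{-cN})$ we have $T\le2N/\nu$, and then $ZT\lesssim R^2/N^3$. So the missing part is $O(ge^{-cN})$. Proposition~\ref{red} now gives \eqref{asy}.
\end{proof}

This proves Theorem~\ref{main} for $d>\dc$ and under (b). In the remaining cases it suffices to verify \eqref{crit}.

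\section{Analysis at the upper-critical dimension}\label{s:dc}

From now on $\alpha=2$ and $d=\dc$.

\subsection{Percolation and the Ising model}

Assume (a). Then $G^{*m}(x)\to0$ as $|x|\to\infty$ by the Riemann--Lebesgue lemma (see \cite{ba91} for percolation). Hence $e_s\le(G^{*m}*j_s)(o)\to0$, and \eqref{crit} follows from \eqref{mass}.

Assume (c). The infrared bound \cite{fils,af88} states that $0\le\hat G^{qJ}(k)\lesssim1/\psi(k)$ for $q\in[\frac34,1)$. Since $\psi(k)\asymp|k|^2\log(1/|k|)$ near $0$, the function $\psi^{-2}$ is integrable in four dimensions. Parseval's identity and monotone convergence give (a).

Assume (d). Since $\sup J<1$, the family of bond probabilities $1-e^{-\beta W}$ is critical at $\beta=1$. Let $\chi^{(r)}$ be the susceptibility for the bond probabilities $1-\exp(-(W(\|x\|)-W(r))_+)$. We use the following theorem of Hutchcroft: for such $W$ and $d=3\alpha$, including $\alpha=2$,
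\[
\chi^{(r)}\sum_{x\ne o}\big(W(\|x\|)\wedge W(r)\big)\longrightarrow1\qquad[r\to\infty].
\]
This is the integrated form of the first-moment equation in \cite[Section~I.1.2]{h1}. Its hypothesis, the hydrodynamic condition, is \cite[Theorem~III.1.11]{h3}.

Choose $s$ with $\lambda(s)=1-e^{-W(r)}$. Then $s$ is asymptotic to the sum in the display. Also $J_s$ is dominated by the cut-off probabilities, which equal $J_s/(1-\lambda(s))$. So $\chi_s\le\chi^{(r)}$, and \eqref{crit} follows.

\subsection{Self-avoiding walk: an a priori bound and a local limit}

It remains to prove the following.

\begin{proposition}\label{saw}
For SAW with $d=4$ and $\alpha=2$, the condition \eqref{crit} always holds.
\end{proposition}

We may assume that $\limsup_{s\downarrow0}s\chi_s>1$ at $q=1$. Under this assumption we construct a stationary infinite walk whose past and future are only weakly dependent, and two copies of which have a large difference set. Such a walk cannot be diffusive, so it is sparse on some scales. We then use sparse walks as spacers to bound $\chi_s$. The first step, that strong coupling forces the mean length to be comparable to the susceptibility, has a counterpart for percolation in \cite[Section~III.3]{h3}.

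Write $w=w_J$ and $w_s=w_{J_s}$. Consider SAW with a coupling $q'J_s$, where $q'\le1$, and let $\chi$ be its susceptibility. Let $\sP$ be the probability measure on walks from $o$ that is proportional to the weight. Let $\omega,\omega'$ be independent with law $\sP$, and put $\bar n=\E[|\omega|+1]$. Cutting a walk at a vertex shows that $\bar n\le\chi$.

The defect $e$ in \eqref{mass} is exactly the probability that $\omega$ meets $u+\omega'$, where $u$ has law $j_s$. Write $\omega-\omega'$ for the set of differences of vertices. Since $\#\Lambda_s\asymp s^{-2}$,
\begin{equation}\label{esaw}
e\lesssim s^2\,\E\#(\omega-\omega')\le s^2\bar n^2.
\end{equation}

\begin{lemma}\label{AP}
For small $s$, we have $\sum_{|\gamma|\le1/s}w_s(\gamma)\lesssim1/s$.
\end{lemma}

\begin{proof}
Fix $q\in[\frac34,1)$ and a large constant $b$. For small $s\le1/(4b)$, let $y(s)=1/\chi(q(1-bs)J_s)$. Then
\[
y'=q(1-bs)(1-e)+\frac{b}{1-bs}(\bar n-1)\,y.
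\]
By \eqref{esaw} there is a $c>0$ such that $\bar n\le c/s$ implies $e\le\frac12$, and hence $y'\ge\frac14$. If instead $\bar n>c/s$, then $y'\ge2y/s$, provided $b=4/c$ and $s$ is small. Since $y(0+)>0$, it follows that $y\ge s/8$. Letting $q\uparrow1$ gives $\sum_\gamma(1-bs)^{|\gamma|}w_s(\gamma)\le8/s$.
\end{proof}

For a sequence of steps $(X_i)_{i\in\Z}$, write $\omega_n=X_1+\dots+X_n$. For two independent such sequences, put
\[
v_N=N^{-2}\,\E\#\big(\omega_{[0,N)}-\omega'_{[0,N)}\big).
\]

\begin{lemma}\label{local}
There is a stationary law $\sQ$ for $(X_i)_{i\in\Z}$ with the following properties.
\begin{itemize}
\item[(i)] The walk is self-avoiding, and $\sQ(\omega_{[0,N]}=\gamma)\le Cw(\gamma)$ for all $N$ and $\gamma$.
\item[(ii)] $\sQ\le C\,\sP^-\otimes\sP^+$, for some laws $\sP^-$ of $(X_i)_{i\le0}$ and $\sP^+$ of $(X_i)_{i\ge1}$.
\item[(iii)] $\inf_Nv_N>0$ under $\sQ\otimes\sQ$.
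\end{itemize}
\end{lemma}

\begin{proof}
By our assumption and Lemma~\ref{back}, there are $\eta>0$ and a sequence of couplings $qJ_s$, with $s\to0$, for which $\chi\le2/s$ and $e>\eta$. Along this sequence, \eqref{esaw} gives
\begin{equation}\label{nbar}
\bar n\asymp\chi\asymp1/s,\qquad\E\#(\omega-\omega')\gtrsim\bar n^2.
\end{equation}
Choose a pair $(\omega,i)$, with $0\le i\le|\omega|$, with probability proportional to the weight of $\omega$. Record the steps as seen from $\omega_i$, with a cemetery symbol beyond the two ends. The normalizing constant is $\bar n\chi\asymp\chi^2$.

Dropping the mutual avoidance of the pieces gives the bound in (i). It also gives (ii), with $\sP^\pm$ obtained from $\sP$. Under $\sP$, the first $N$ steps form $\gamma$ with probability at most $w(\gamma)$. So all these laws are tight, and we pass to subsequential limits. The probability that $i$ is within $N$ of an end is at most $2N/\bar n\to0$. Hence the limit $\sQ$ is stationary and has no cemetery symbols.

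For (iii), cover each of the two walks by all of its blocks of $N$ consecutive times, truncated at the ends. Each point of $\omega-\omega'$ lies in at least $N^2$ differences of blocks. Before the limit is taken, this gives
\[
\E\#(\omega-\omega')\le\bar n^2v_N+O(N\bar n+N^2).
\]
Now use \eqref{nbar}.
\end{proof}

\subsection{The local limit is not diffusive}

The next lemma is a variant of a mixing theorem of Berbee \cite{berbee}. We include the short proof.

\begin{lemma}\label{mix}
The tail $\sigma$-field $\bigcap_n\sigma(X_i:i>n)$ is purely atomic under $\sQ$. For each atom $\Gamma$, the law $\sQ_\Gamma=\sQ(\cdot\,|\,\Gamma)$ is invariant under a shift by some $p\ge1$.

Moreover, fix $k$ and $\eta>0$. For all large $n\in p\mathbb N$ and all $r\ge0$, there is a coupling of $\sQ_\Gamma$ with a random walk $(S_l)$ with i.i.d.\ steps such that, with probability at least $1-\eta$,
\begin{equation}\label{couple}
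\big|n^{-1/2}(\omega_{r+ln}-\omega_r)-S_l\big|\le\eta\qquad[0\le l\le k].
\end{equation}
\end{lemma}

\begin{proof}
Let $(\Gamma_i)$ be a finite partition into tail events. Approximate it by a partition $(F_i)$ that depends only on the steps up to some time $n$. By stationarity we can apply Lemma~\ref{local}(ii) at time $n$. The Cauchy--Schwarz inequality then gives $\sum_i\sQ(F_i\cap\Gamma_i)^{1/2}\le\sqrt C$. Hence $\sum_i\sQ(\Gamma_i)^{1/2}\le\sqrt C$ for every such partition, which excludes a non-atomic part. The shift permutes atoms of equal mass, so each atom is periodic.

The law $\sQ_\Gamma$ is absolutely continuous with respect to a product measure. Hence it has a density $F$ with respect to the product of its own past and future marginals. Under that product,
\[
\E[F\,|\,(X_i)_{i\le0},(X_i)_{i>a}]\longrightarrow\E[F\,|\,(X_i)_{i\le0}]=1\quad\text{in $L^1$ as $a\to\infty$.}
\]
For finite sums of product functions, this convergence follows from reverse martingale convergence and the triviality of the tail. It extends to $F$ by approximation. Thus a past and a future separated by $a$ steps are asymptotically independent in total variation. By periodicity, this is uniform in the position of the gap.

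Now discard the first $a$ steps from each of $k$ consecutive blocks of length $n$. For large $a$, the remaining parts are close to i.i.d.\ in total variation. For fixed $a$, the discarded steps are negligible on the scale $\sqrt n$.
\end{proof}

\begin{lemma}\label{nontight}
For some atom $\Gamma$, the sequence $\omega_n/\sqrt n$ is not tight under $\sQ_\Gamma$.
\end{lemma}

\begin{proof}
Suppose that it is tight for every atom. We show that $v_N\to0$ under $\sQ_\Gamma\otimes\sQ_{\Gamma'}$ for any two atoms. By dominated convergence, this contradicts Lemma~\ref{local}(iii).

Let $p$ be a common period. Covering by blocks shows that $\limsup_Nv_N\le v_{N_0}$ for every $N_0\in p\mathbb N$. Let $n\to\infty$ in $p\mathbb N$, along a sequence on which $\omega_n/\sqrt n$ and $\omega'_n/\sqrt n$ converge in law. By \eqref{couple}, the finite-dimensional laws of $(\omega_{ln}/\sqrt n)_l$ converge to those of a random walk $(S_l)$. Define $(S'_l)$ in the same way.

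The law of $S_k/\sqrt k$ is a limit of the laws of $\omega_{kn}/\sqrt{kn}$, so these laws are tight in $k$. Therefore the steps of $S$ have mean zero and finite variance \cite[Section~10.1]{lt}. The same holds for $S'$.

Given $\eta>0$, choose $M$ such that $|\omega_{ln+r}-\omega_{ln}|\le M\sqrt n$ with probability at least $1-\eta$, for each $l$ and each $r<n$. Choose it so that the same holds for $\omega'$. The exceptional times contribute at most $2\eta$ to $v_{kn}$. Hence
\[
\limsup_Nv_N\le2\eta+\E\,{\rm Leb}\bigg(\bigcup_{l,l'<k}{\rm Ball}\Big(\frac{S_l-S'_{l'}}{\sqrt k},\frac{3M}{\sqrt k}\Big)\bigg).
\]
The volume on the right is $O(M^4)$, uniformly in $k$. By Donsker's theorem, the upper limit of its mean as $k\to\infty$ is at most $V=\E\,{\rm Leb}(\Omega)$. Here $\Omega=\{W_t-W'_{t'}:t,t'\in[0,1]\}$, and $W,W'$ are independent centered Brownian motions in $\R^4$, possibly degenerate.

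Finally, $V=0$ by L\'evy's argument for the area of planar Brownian motion. The corresponding set for the time square $[0,2]^2$ has mean volume $4V<\infty$, by scaling. It is the union of four sets of mean volume $V$, so their overlaps are null. After recentering at $W_1-W'_1$, the sets for $[0,1]^2$ and $[1,2]^2$ are independent copies of $\Omega$. Hence $\int\mathbb P(z\in\Omega)^2\dd z=0$, and so $V=0$.
\end{proof}

Fix an atom $\Gamma$ as in Lemma~\ref{nontight}. Call a walk \emph{$(N,\eta)$-thin} if every ball of radius $\sqrt N$ contains at most $\eta N$ of its vertices. Subwalks of a thin walk are thin.

\begin{lemma}\label{thin}
For every $\eta>0$ there are arbitrarily large $N$ such that $\omega_{[0,N]}$ is $(N,\eta)$-thin with $\sQ_\Gamma$-probability at least $\frac34$.
\end{lemma}

\begin{proof}
There are $c>0$ and a sequence $n\to\infty$ in $p\mathbb N$ such that $\sQ_\Gamma(|\omega_n|>L_n\sqrt n)\ge c$, with $L_n\to\infty$. Fix a large $k$, and put $N=kn$ and $a=\sqrt k+1$.

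For each $r<n$, take the walk $S$ from \eqref{couple}, with error $1/k$. By periodicity, its step $Y$ satisfies $\mathbb P(|Y|>L_n/2)\ge c/2$ for large $n$. Let $M$ be the largest number of indices $l\le k$ for which $S_l$ lies in a common ball of radius $a$. We claim that $\E M\lesssim k^{7/8}$. There are two cases.

Suppose that every cube of side $2a$ contains $Y$ with probability at most $1-k^{-1/2}$. Then some coordinate of $Y$ lies in each interval of length $2a$ with probability at most $1-k^{-1/2}/4$. The Kolmogorov--Rogozin inequality \cite[Chapter~III]{petrov} gives $\mathbb P(|S_l|\le2a)\lesssim k^{1/4}l^{-1/2}$. Counting pairs of indices, we obtain $\E M^2\lesssim k^{7/4}$.

Otherwise some cube of side $2a$ contains $Y$ with probability more than $1-k^{-1/2}$. This cube contains a point of norm larger than $L_n/2$. For large $n$, every step in the cube advances by more than $2a$ in one fixed direction. A run of such steps visits a given ball of radius $a$ at most once. So $M$ is at most one plus the number of other steps, and $\E M\le1+\sqrt k$.

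This proves the claim. Summing over $r<n$, the largest number of vertices of $\omega_{[0,N]}$ in a ball of radius $\sqrt N$ has mean $O(Nk^{-1/8})$. Markov's inequality completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{saw}}

We choose the parameters in the following order: a small $a\le\frac14$ depending only on $\sQ_\Gamma$; large integers $T$ and $k$; $M=kT$; a small $\eta$; and a large $N$ from Lemma~\ref{thin}. Below, ``thin'' means $(N,\eta)$-thin, and the constants do not depend on $T,k,\eta,N$. Put
\[
s=M/N,\qquad s'=a/N,\qquad K=J_{s'}-J_s.
\]
We record three facts.

First, Lemma~\ref{AP} gives
\begin{equation}\label{f1}
\sum_{|\gamma|\le4N}w_{s'}(\gamma)\le C_2N.
\end{equation}

Second, thin walks carry a comparable weight. By Lemma~\ref{local}(i), $\E_{\sQ_\Gamma}[1-J_{s'}(X_i)/J(X_i)]\le Cs'$ for each $i$. For every $l\le N$, the thin walks with $l$ steps therefore have total $w_{s'}$-weight at least
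\[
c\,\E_{\sQ_\Gamma}\bigg[\mathbf 1\{\omega_{[0,l]}\text{ is thin}\}\prod_{i=1}^l\frac{J_{s'}(X_i)}{J(X_i)}\bigg]\ge c\Big(\frac34-Ca\Big).
\]
Let $\mathcal A$ be the set of thin walks with at most $N$ steps. For small $a$, we conclude that
\begin{equation}\label{f2}
\sum_{\gamma\in\mathcal A}w_{s'}(\gamma)\ge c_2N.
\end{equation}

Third, thin walks are easy to avoid. Let $u$ have the law $K/\|K\|_1$. Its point probabilities are $O(s^2)$, and its support is covered by a bounded number of balls of radius $\sqrt N$. Suppose that $\gamma$ is thin and $|\gamma'|\le N$. Then, for any $z$,
\begin{equation}\label{f3}
\mathbb P\big(\gamma\cap(z+u+\gamma')\ne\varnothing\big)\le C\cdot N\cdot\eta N\cdot s^2=C\eta M^2.
\end{equation}
We choose $\eta$ so that this is at most $1/(6k^2)$.

Since $J_{s'}=J_s+K$, the sum in \eqref{f1} counts walks in which each step is either \emph{unmarked}, with weight $J_s$, or \emph{marked}, with weight $K$. Let $x/s$ be the total $w_s$-weight of the thin walks with at most $T/s$ steps. Let $y/s$ be the same quantity for the walks that are not thin. Note that $T/s\le N$ and $\|K\|_1=s(1-a/M)\ge s/2$.

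To bound $y$, concatenate the following five pieces: a walk of $\mathcal A$ with any marking, a marked step, an unmarked walk counted by $y$, a marked step, and another walk of $\mathcal A$ with any marking. By \eqref{f3}, at least half of the total weight is carried by self-avoiding concatenations. The middle piece is the only maximal unmarked stretch that is not thin, so the pieces can be recovered from the result. By \eqref{f1} and \eqref{f2},
\[
\frac12(c_2N)^2\Big(\frac s2\Big)^2\frac ys\le C_2N,\qquad\text{so that}\qquad y\le\frac CM.
\]

To bound $x$, join $k$ unmarked walks counted by $x$ with $k-1$ marked steps. Again at least half of the weight is self-avoiding, and the pieces can be recovered. The result has at most $N+k$ steps. Hence
\[
\frac12\Big(\frac xs\Big)^k\|K\|_1^{k-1}\le C_2N,\qquad\text{so that}\qquad x\le\frac{(2C_2kT)^{1/k}}{1-a/M}.
\]
For fixed $T$ and large $k$, these bounds give $x+y\le1+1/T$.

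Let $c_l$ be the total $w_s$-weight of the walks with exactly $l$ steps. We have shown that $\sum_{l\le T/s}c_l\le(1+1/T)/s$. In particular, $c_{l_0}\le3/T$ for some $1\le l_0\le T/s$. The sequence $(c_l)$ is submultiplicative, so
\[
s\chi_s\le\frac{s\sum_{l<l_0}c_l}{1-c_{l_0}}\le\frac{1+1/T}{1-3/T}.
\]
Here $T$ is arbitrarily large, and $s=M/N$ is arbitrarily small. This proves \eqref{crit}, and completes the proofs of Proposition~\ref{saw} and Theorem~\ref{main}. \qed

\end{document}
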